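\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\St}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\weakstar}{\stackrel{*}{\rightharpoonup}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[2]

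\title{The inhomogeneous incompressible Navier--Stokes system as the low Mach number limit of a two-fluid system with ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We let the Mach number tend to zero in a three-dimensional flow of two immiscible viscous compressible fluids of different densities. The data are large and ill-prepared, and the sound waves cannot escape to infinity. We prove that global finite-energy weak solutions converge to a weak solution of the inhomogeneous incompressible Navier--Stokes system, with strong convergence of the velocity. If the fluids are finely mixed in some region, without layering and on a scale large compared with the Mach number, this holds in every bounded Lipschitz domain and on the torus. If the initial partition is a fixed measurable set, it holds in every container with an edge of opening at most a right angle. For equal adiabatic exponents it also holds in every smooth container whose boundary is not real analytic. The last two results extend to non-isentropic flows with a Baire-generic bounded initial entropy.
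\end{abstract}

\section{Introduction}

Is a slow flow of two compressible fluids close to a flow of two incompressible ones? For a single barotropic fluid the answer is yes, even when the data carry sound waves whose velocity is as large as that of the flow. In a container these waves do not escape, but their mean stress produces only a gradient, which is absorbed by the pressure \cite{LM}. For two fluids of different densities this cancellation is lost. Sound pushes on density gradients, and the resulting flow changes the frequencies of the sound. Since \cite{BDGL,MS2}, this coupling has been the obstacle to the low Mach number limit with density variations of order one in bounded and periodic domains.

The question is also one about the choice of a macroscopic model. Burtea and Zatorska \cite{BZ} proved that, at a fixed Mach number, increasingly fine mixtures of two segregated fluids converge to the one-velocity Baer--Nunziato system. We take the same equations and the same kind of oscillating partitions, and let the Mach number vanish as well. We show that the segregation of the fluids, combined with viscosity, removes the sound waves at positive times. No information on the acoustic spectrum is needed.

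\subsection{The mesoscopic model and ill-prepared data}

Let $\Omega$ be a bounded Lipschitz domain in $\R^3$ or the torus $\T^3$, and let $Q_T=(0,T)\times\Omega$ with $T>0$ arbitrary. At Mach number $\eps$, the partial densities $r,q$ and the common velocity $u$ satisfy
\begin{equation}\label{twofluid}
\left\{\begin{aligned}
&\partial_tr+\diver(ru)=0,\qquad \partial_tq+\diver(qu)=0,\\
&\partial_t((r+q)u)+\diver((r+q)u\otimes u)+\eps^{-2}\nabla\bigl(p_+(r)+p_-(q)\bigr)=\diver\St(Du),
\end{aligned}\right.
\end{equation}
with $u=0$ on $\partial\Omega$. Here $\St(Du)=2\mu Du+\lambda\tr(Du)\mathbb I$, where $\mu>0$ and $\lambda+\frac23\mu\ge0$, and
\[
p_\pm(\vr)=(\vr/a_\pm)^{\gamma^\pm},\qquad a_+\ne a_- .
\]
The numbers $a_\pm>0$ are the densities of the two fluids at the ambient pressure. Their ratio is arbitrary.

Given $\eps_k\to0$, typical data are
\begin{equation}\label{data}
r_k^0=\chi_ka_+(1+\eps_k\sigma_k^0),\qquad q_k^0=(1-\chi_k)a_-(1+\eps_k\sigma_k^0),\qquad u_k|_{t=0}=u_k^0 .
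\end{equation}
The partitions $\chi_k:\Omega\to\{0,1\}$ converge weakly-* to some $\alpha^0$, while $\sigma_k^0$ is bounded in $L^\infty$ and $u_k^0$ in $L^2$. Neither $\sigma_k^0$ nor $\diver u_k^0$ is assumed small. Such data are called ill-prepared.

\subsection{The macroscopic system and the main result}

The limit system is
\begin{equation}\label{macro}
\left\{\begin{aligned}
&\partial_tR+\diver(RU)=0,\qquad\diver U=0,\\
&\partial_t(RU)+\diver(RU\otimes U)+\nabla\Pi=\mu\Delta U ,
\end{aligned}\right.
\end{equation}
with $U=0$ on $\partial\Omega$. The density is $R=\alpha a_++(1-\alpha)a_-$, where $\alpha$ is the volume fraction of the first fluid. Theorem~\ref{main} states that a subsequence of any sequence of finite-energy weak solutions converges to a weak solution of \eqref{macro}, and that $u_k\to U$ strongly in $L^2(Q_T)$. It applies in three situations.
\begin{enumerate}[label=(\roman*)]
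\item The set $\{0<\alpha^0<1\}$ has positive measure, and on it the partition oscillates without layering at a scale $\eta_k\gg\eps_k$. The domain and the exponents are arbitrary.
\item The partitions converge strongly, and $\Omega$ has an edge of opening at most $\pi/2$, as a box or a finite cylinder does. The exponents are arbitrary.
\item The partitions converge strongly, $\gamma^+=\gamma^-$, and $\partial\Omega$ is of class $C^{2+\nu}$ but not real analytic.
\end{enumerate}
In (ii) and (iii) no regularity of the interface is required, at any time. Case (i) includes the torus, where strong convergence is false for a single fluid.

\subsection{General background and outline of the proof}

The incompressible limit of smooth barotropic flows goes back to Klainerman and Majda \cite{KM}. For weak solutions with ill-prepared data it was proved by Lions and Masmoudi \cite{LM}, and in the whole space by Desjardins and Grenier \cite{DG}. The work closest to ours is that of Desjardins, Grenier, Lions and Masmoudi \cite{DGLM}. They showed that a no-slip wall damps the waves of a single fluid, unless an overdetermined eigenvalue problem has a solution. In all these results the limiting density is constant, so the acoustic operator is known in advance.

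With a variable limiting density, that operator depends on the solution. M\'etivier and Schochet \cite{MS1} and Alazard \cite{Al} treated smooth non-isentropic flows in the whole space and in exterior domains, where the waves disperse. In the periodic case, the formal analysis of Bresch, Desjardins, Grenier and Lin \cite{BDGL} produces an additional force in \eqref{macro}, and the averaging method of \cite{MS2} meets the problem of crossing eigenvalues in dimension greater than one. Low Mach number limits of two-fluid models with algebraic closure have recently been studied by relative energy methods \cite{Le,LLZ}; the latter paper concerns local strong solutions with well-prepared data. We know of no earlier convergence theorem for ill-prepared data and density variations of order one in a three-dimensional bounded or periodic domain.

The proof rests on four observations.
\begin{enumerate}
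\item \emph{Surviving waves have finite dissipation.} We rescale time by $\eps$ around a time at which the maximal function of the dissipation is bounded. The limit solves a wave system with frozen coefficients, and its frequency components have velocities in $H^1_0(\Omega)$. It is therefore enough to exclude such standing waves, one time slice at a time.
\item \emph{A standing wave is irrotational.} Its momentum is a gradient, and the density of a segregated state omits intermediate values. The renormalization theorem of DiPerna and Lions \cite{DL} then shows that its velocity is curl-free too. This restores unique continuation, although the density is only measurable.
\item \emph{A mixture that is not layered cannot vibrate.} We prove that the two-point correlation of the partition is transported by the linearized limit flow. The method is that of the effective viscous flux \cite{Li,Hi,BZ}, applied to the whole velocity gradient. Hence a mixture never becomes layered, and standing waves vanish on it. This reflects the viscous absorption of sound in emulsions \cite{EC}.
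\item \emph{The wall provides the remaining rigidity.} An irrotational standing wave solves an obstacle-type problem whose free boundary is $\partial\Omega$. Such a boundary has no sharp edge, and for constant compressibility it is analytic. These arguments adapt ideas from the Pompeiu problem \cite{Wi}, free boundary regularity \cite{KN} and corner scattering \cite{BPS,SS}.
\end{enumerate}

\paragraph{Organization of the paper.}
Section~\ref{s2} gives the definitions and the main theorem, and Section~\ref{s3} the uniform estimates. Section~\ref{s4} follows the microstructure in time. Standing waves are excluded in Section~\ref{s5}, the fast oscillations are identified in Section~\ref{s6}, and Section~\ref{s7} concludes.

\section{Definitions and main result}\label{s2}

\subsection{Weak solutions to the labelled system}

We label each particle by its density $a$ at the ambient pressure. Fix
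\begin{equation}\label{A}
\text{a compact set }\cA\subset(0,\infty)\text{ with empty interior},\qquad \gamma\in C(\cA),\quad\gamma_*:=\min\gamma>\tfrac32 .
\end{equation}
With $\vr=az$ and $m=\vr u$, we consider
\begin{equation}\label{lab}
\left\{\begin{aligned}
&\partial_ta+u\cdot\nabla a=0,\qquad\partial_tz+\diver(zu)=0,\\
&\partial_tm+\diver(m\otimes u)+\eps^{-2}\nabla z^{\gamma(a)}=\diver\St(Du).
\end{aligned}\right.
\end{equation}
Segregated solutions of \eqref{twofluid} correspond to $\cA=\{a_+,a_-\}$, $\gamma(a_\pm)=\gamma^\pm$ and $z=r/a_++q/a_-$. For constant $\gamma$, \eqref{lab} describes a polytropic gas with transported entropy $-\gamma\log a$. The energy is
\[
E=\int_\Omega\Bigl[\tfrac12\vr|u|^2+\eps^{-2}H(a,z)\Bigr]\dd x,\qquad H(a,z)=\frac{z^{\gamma(a)}-1-\gamma(a)(z-1)}{\gamma(a)-1}.
\]
If $\Omega\subset\R^3$, we set $u=0$, $z=1$ and $a=\min\cA$ outside $\Omega$. On the torus, functions are extended periodically and $H^1_0$ means $H^1$.

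\begin{definition}[Weak solution]\label{def}
Let $(a^0,z^0,m^0)$ be data with $a^0\in\cA$ a.e.\ and finite energy $E^0$. A triple $(a,z,u)$ with $a\in\cA$ and $z\ge0$ a.e.\ and $u\in L^2(0,T;H^1_0(\Omega))$ is a weak solution of \eqref{lab} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item For every $f\in C(\cA)$,
\begin{equation}\label{transp}
\partial_t(zf(a))+\diver(zf(a)u)=0,\qquad\partial_tf(a)+\diver(f(a)u)=f(a)\diver u
\end{equation}
weakly in $[0,T)\times\R^3$, with data $z^0f(a^0)$ and $f(a^0)$.
\item The momentum equation holds weakly, with datum $m^0$, for test functions in $C_c^\infty([0,T)\times\Omega)$.
\item $E(t)+\int_0^t\!\int_\Omega\St(Du):Du\le E^0$ for almost every $t$.
\end{enumerate}
\end{definition}

\begin{remark}[Existence]
Let $\partial\Omega$ be of class $C^{2+\nu}$ and $z^0>0$ a.e. For two fluids with distinct exponents $\gamma^\pm\ge9/5$, global weak solutions are given by Wen \cite[Theorem 1.2]{We} and by \cite[Corollary 2.3]{BZ}. Indeed, a rescaling of mass and time turns the pressure into $r^{\gamma^+}+q^{\gamma^-}$, and $E$ differs from the energy used there by conserved quantities.

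For constant $\gamma\ge9/5$, the results of \cite{Ma} and \cite[Theorem 1]{NP} give solutions $(\vr,z,u)$ with comparable densities in $L^2(Q_T)$. Put $a=\vr/z$, and $a=\min\cA$ on the vacuum. Then \eqref{transp} follows by renormalization \cite{DL,No}, and the choice $f=\operatorname{dist}(\cdot,\cA)$ shows that $a\in\cA$. For periodic and Lipschitz domains see \cite[Remark 2.3]{NP} and Remark~\ref{exh} below. Our theorem does not depend on how the solutions are constructed.
\end{remark}

\subsection{The main result}

Let $\eps_k\to0$, and let the data satisfy
\begin{equation}\label{hyp}
\sup_kE_k^0<\infty,\qquad a_k^0\weakstar R^0,\qquad (a_k^0)^2\weakstar Y^0,\qquad m_k^0\rightharpoonup m^0\ \text{ in }L^{6/5}(\Omega).
\end{equation}
The \emph{mixed set} is $\cM^0=\{Y^0>(R^0)^2\}$. It is null exactly when $a_k^0$ converges strongly. For the data \eqref{data} it is $\{0<\alpha^0<1\}$.

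\begin{definition}[Mixture without layering]\label{mix}
A function on $\R^3$ is \emph{layered} if it is a.e.\ equal to a function of $e\cdot y$, for some vector $e$. The data form a \emph{mixture without layering} if there are $\eta_k\to0$ with $\eps_k/\eta_k\to0$ such that
\[
a_k^0(x)\,a_k^0(x+\eta_ky)\weakstar\cC^0(x,y)\quad\text{in }L^\infty(\Omega\times\R^3),
\]
and $\cC^0(x,\cdot)$ is not layered for almost every $x\in\cM^0$.
\end{definition}

For a periodic pattern $a_k^0(x)=\mathsf a(x/\eta_k)$ one has $2(\cC^0(0)-\cC^0(y))=\|\mathsf a(\cdot+y)-\mathsf a\|_{L^2}^2$, so $\cC^0$ is layered only if $\mathsf a$ is. Every measurable $\alpha^0$ with values in $[0,1]$ is the limit of mixtures without layering. It suffices to place in each cell of side $\eta_k$ a concentric cube whose relative volume is the cell average of $\alpha^0$.

\begin{definition}[Sharp edge]
The domain has a \emph{sharp edge} at $x_0\in\partial\Omega$ if, in some orthonormal coordinates centred at $x_0$, the indicator of $\ell^{-1}\Omega$ converges in $L^1_{\rm loc}$ as $\ell\to0$ to the indicator of a set $\mathcal K\subset\{x_1>0,\ x_2>0\}$.
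\end{definition}

\begin{theorem}[Low Mach number limit]\label{main}
Assume \eqref{A} and \eqref{hyp}, and let $(a_k,z_k,u_k)$ be weak solutions of \eqref{lab} with $\eps=\eps_k$. Suppose that one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\cM^0|>0$, and the data form a mixture without layering.
\item $|\cM^0|=0$, and $\Omega$ has a sharp edge.
\item $|\cM^0|=0$, $\gamma$ is constant, and there is a point near which $\partial\Omega$ is of class $C^{2+\nu}$, $0<\nu<1$, but in no neighbourhood of which it is real analytic.
\end{enumerate}
Then, for a subsequence,
\[
\vr_k\to R\ \text{ in }C_{\rm weak}([0,T];L^{3/2}),\qquad
u_k\to U\ \text{ weakly in }L^2(0,T;H_0^1)\text{ and strongly in }L^2(Q_T).
\]
The pair $(R,U)$ is a weak solution of \eqref{macro}. That is, $\diver U=0$, the continuity equation holds with datum $R^0$, and
\begin{equation}\label{weakmacro}
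\int_{Q_T}\bigl[RU\cdot\partial_t\varphi+RU\otimes U:\nabla\varphi-\mu\nabla U:\nabla\varphi\bigr]+\int_\Omega m^0\cdot\varphi(0)=0
\end{equation}
for every divergence-free $\varphi\in C_c^\infty([0,T)\times\Omega)$. For almost every $t$,
\begin{equation}\label{enmacro}
\frac12\int_\Omega R|U|^2(t)+\mu\int_0^t\!\int_\Omega|\nabla U|^2\le\liminf_kE_k^0 .
\end{equation}
In cases \textup{(ii)} and \textup{(iii)}, moreover, $\vr_k\to R$ strongly in $L^{3/2}(Q_T)$ and $R\in\cA$ a.e.
\end{theorem}

\begin{remark}[Generic entropy]
Among the functions in $L^\infty(\Omega)$ with positive essential infimum, those whose essential range has empty interior form a dense $G_\delta$ set. Indeed, for each rational interval, omitting some subinterval of it is an open and dense property. Thus, in the domains of (ii) and (iii), the theorem gives the non-isentropic limit for a generic bounded initial entropy.
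\end{remark}

\begin{remark}[Rounded edges]\label{exh}
The proof uses the momentum equation only with test functions supported in compact subsets of $\Omega$ independent of $k$. The theorem therefore also holds for solutions in smooth domains $\Omega_k$ that exhaust $\Omega$, extended by $u_k=0$, $z_k=1$ and a time-independent label. In this form (ii) applies directly to Wen's solutions.
\end{remark}

\subsection{Comparison with the Baer--Nunziato limit}

Take $\gamma^+=\gamma^-$ and a constant $\alpha^0\in(0,1)$ on the torus. Every barotropic Navier--Stokes flow then gives a solution of the Baer--Nunziato system of \cite{BZ}, with constant volume fraction and equal phase pressures. For ill-prepared data such flows keep their sound waves as $\eps\to0$ \cite{LM}. By case (i), a mixture without layering at a scale $\eta\gg\eps$ does not. The one-velocity description is therefore not uniformly valid in the Mach number.

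Some questions remain open. A formal computation gives the absorption rate $(\eta/\eps)^2$ for $\eta\ll\sqrt\eps$, but we do not prove that the condition $\eta\gg\eps$ is optimal. The theorem does not cover a fixed interface on the torus or in an analytic container, nor a fixed smooth non-constant entropy. Finally, the right-hand side of \eqref{enmacro} includes the initial acoustic energy; we do not show that it can be removed.

\section{Proof of Theorem \ref{main}--preliminaries}\label{s3}

\subsection{Uniform estimates}

Constants are independent of $k$, and we often omit this index. We write $L^pX$ for $L^p(0,T;X)$. Since $H\ge c|z-1|^2$ for $z\le2$ and $H\ge cz^{\gamma_*}$ for $z\ge2$, the energy inequality gives
\begin{equation}\label{est1}
\|\sqrt\vr\,u\|_{L^\infty L^2}+\|\nabla u\|_{L^2L^2}+\|z\|_{L^\infty L^{\gamma_*}}\le C,\qquad\|z-1\|_{L^\infty L^{3/2}}\le C\eps .
\end{equation}
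The set $\{z(t)<1/2\}$ has measure at most $C\eps^2$. Hence, for almost every $t$,
\begin{equation}\label{est2}
\|u(t)\|_{L^2}^2\le C+C\eps^{4/3}\|u(t)\|_{H^1}^2 .
\end{equation}
In particular $u$ is bounded in $L^2H^1$, also on the torus. With $1/q_0=1/\gamma_*+1/3<1$, H\"older's inequality yields
\begin{equation}\label{est3}
\|m(t)\|_{L^{6/5}}\le C,\quad\|(z-1)u(t)\|_{L^{6/5}}\le C\eps\|u(t)\|_{H^1},\quad\|m\otimes u(t)\|_{L^{q_0}}\le C\|u(t)\|_{H^1}^2 .
\end{equation}
Put $\sigma=(z-1)/\eps$ and $p=(z^{\gamma(a)}-1)/\eps$. Then $p-\gamma(a)\sigma=(\gamma(a)-1)H/\eps$, so
\begin{equation}\label{est4}
\|\sigma\|_{L^\infty L^{3/2}}\le C,\qquad\|p-\gamma(a)\sigma\|_{L^\infty L^1}\le C\eps .
\end{equation}
We use the weakly continuous representatives in time of $f(a)$, $zf(a)$ and $m$.

\subsection{Convergence following from the uniform estimates}

Two elementary facts will be used repeatedly.
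\begin{enumerate}[label=(F\arabic*)]
\item If $F_k$ is bounded in $L^\infty$, $F_k\to F$ in $C_{\rm weak}([0,T];L^2)$, and $G_k\rightharpoonup G$ in $L^2H^1$, then $F_kG_k\to FG$ in distributions. This holds because $F_k\to F$ in $C([0,T];H^{-1}_{\rm loc})$.
\item A conservation law in $\Omega$ whose flux is bounded by $C|w|$, with $w\in H_0^1(\Omega)$, remains valid in $\R^3$ after extension by zero. To see this, cut off near $\partial\Omega$ and use Hardy's inequality.
\end{enumerate}

By \eqref{transp} and the Arzel\`a--Ascoli theorem, we may assume that
\[
u_k\rightharpoonup U\ \text{ in }L^2H_0^1,\qquad a_k\to R,\quad a_k^2\to Y\ \text{ in }C_{\rm weak}([0,T];L^2).
\]
By \eqref{est1}, $\vr_k\to R$ as stated in the theorem. By \eqref{est3} and (F1), $m_k\rightharpoonup RU$, and we can pass to the limit in the first equation of \eqref{transp} with $f(a)=1,a,a^2$. Thus $\diver U=0$, and $R$ and $Y$ solve the transport equation with data $R^0$ and $Y^0$.

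We recall from \cite{DL} that $U$ has a measure-preserving flow $X$, and that a bounded solution of $\partial_tc+\diver(cU)=S\in L^1$ satisfies
\begin{equation}\label{flow}
c(t,X(t,x))=c(0,x)+\int_0^tS(s,X(s,x))\dd s\quad\text{a.e.}
\end{equation}
The set $\cM(t)=\{Y(t)>R(t)^2\}$ is therefore the image of $\cM^0$ under the flow, and $|\cM(t)|=|\cM^0|$. On its complement $a_k(t)\to R(t)$ strongly in $L^2$. Hence, for almost every $t$,
\begin{equation}\label{pure}
R(t)\in\cA\quad\text{a.e. in }\Omega\setminus\cM(t).
\end{equation}
This also proves the last assertion of the theorem.

Finally, for divergence-free $\psi\in C_c^\infty(\Omega)$, the momentum equation shows that $t\mapsto\int m_k\cdot\psi$ is equicontinuous. So, for almost every $t$ and all such $\psi$,
\begin{equation}\label{sol}
\int_\Omega m_k(t)\cdot\psi\longrightarrow\int_\Omega R(t)U(t)\cdot\psi .
\end{equation}

\section{Transport of the microstructure}\label{s4}

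This section concerns case (i) only.

\subsection{Weak continuity of the velocity gradient}

For a function $g$ on $\R^3$ write $g_\ell=\ell^{-3}g(\cdot/\ell)$. Fix a radial $\phi\in C_c^\infty(B_1)$ with $\int\phi=1$ and $\int|x|^2\phi=0$. Set $h=\max\{\sqrt{\eps\eta},\eta^2\}$, so that
\begin{equation}\label{h}
\eps/h\to0,\qquad h/\eta\to0,\qquad\eta|\log h|\to0 .
\end{equation}

\begin{lemma}\label{flux}
Let $\Theta_k\weakstar\Theta$ in $L^\infty(Q_T)$, with supports in a fixed compact subset of $Q_T$. Suppose that
\[
\partial_t\Theta_k+\diver(\Theta_ku_k)=S_k+\diver J_k,\qquad
\|S_k\|_{L^2L^2}+\eta_k^{-1}\|J_k\|_{L^2L^2}+\|J_k\|_{L^2L^6}\le C .
\]
Then $\int_{Q_T}\Theta_k\nabla(\phi_{h_k}*u_k)\to\int_{Q_T}\Theta\nabla U$.
\end{lemma}

\begin{proof}
Write $D_t=\partial_t+u\cdot\nabla$. For $g\in C_c^\infty(B_1)$ and small $\ell$,
\[
D_t(g_\ell*\Theta_k)=g_\ell*(S_k+\diver J_k)+\int\nabla g_\ell(y)\cdot\bigl(u(x)-u(x-y)\bigr)\Theta_k(x-y)\dd y .
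\]
Young's inequality and the bound on $u$ in $L^2H^1$ give
\begin{equation}\label{Dt}
\|D_t(g_\ell*\Theta_k)\|_{L^2L^2}\le C(1+\eta/\ell),\qquad\|D_t(g_\ell*\Theta_k)\|_{L^2L^6}\le C/\ell .
\end{equation}

Let $\kappa=\diver(x\phi)$, so that $\phi_h-\phi_\delta=\int_h^\delta\kappa_\ell\dd\ell/\ell$. This function is radial, and $\int\kappa=\int|x|^2\kappa=0$. Applying Newton's theorem twice, we find $g\in C_c^\infty(B_1)$ with $\kappa=\Delta^2g$. Fix indices $i,j$ and put
\[
\zeta=\ell^4(\partial_jg_\ell*\Theta_k)e_i,\qquad\theta=\diver\Delta\zeta,\qquad\varphi=\curl\curl\zeta .
\]
Since $\Delta^2\zeta=\nabla\theta-\Delta\varphi$,
\[
\int\Theta_k\,\partial_j(\kappa_\ell*u_i)=-\int\Delta^2\zeta\cdot u=\int\theta\diver u-\int\nabla\varphi:\nabla u .
\]
The function $\theta$ and the components of $\varphi/\ell$ are of the form considered in \eqref{Dt}. The equation for $z$ and \eqref{est1} give
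\[
\Bigl|\int\theta\diver u\Bigr|=\Bigl|\int(z-1)D_t\theta\Bigr|\le C\eps/\ell .
\]
Since $\diver\varphi=0$, the pressure disappears when we test the momentum equation with $\varphi$. Writing $m=au+a(z-1)u$ and using \eqref{est3}, we get
\[
\mu\Bigl|\int\nabla\varphi:\nabla u\Bigr|=\Bigl|\int m\cdot D_t\varphi\Bigr|\le C(\ell+\eta+\eps).
\]
Integration in $\ell$ yields, for small fixed $\delta$,
\[
\Bigl|\int\Theta_k\nabla\bigl((\phi_h-\phi_\delta)*u\bigr)\Bigr|\le C\bigl(\delta+\eta|\log h|+\eps/h\bigr).
\]
The equation for $\Theta_k$ gives convergence in $C_{\rm weak}([0,T];L^2)$. Hence $\int\Theta_k\nabla(\phi_\delta*u_k)\to\int\Theta\nabla(\phi_\delta*U)$ by (F1). Let $k\to\infty$, using \eqref{h}, and then $\delta\to0$.
\end{proof}

\subsection{The two-point correlation}

\begin{proposition}\label{corr}
For a subsequence, $\cC_k(t,x,y)=a_k(t,x)a_k(t,x+\eta_ky)$ converges weakly-* in $L^\infty(\Omega\times\R^3)$, uniformly in $t$, to a function $\cC$. For almost every $t$ and almost every $x\in\cM(t)$, the function $\cC(t,x,\cdot)$ is not layered.
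\end{proposition}

\begin{proof}
For $s\in[0,1]$ set $x_1=x-s\eta y$, $x_2=x+(1-s)\eta y$, and
\[
A^s=a(x_1)a(x_2),\qquad\bar u=(1-s)u(x_1)+su(x_2),\qquad\delta u=\frac{u(x_2)-u(x_1)}\eta .
\]
The product of two solutions of \eqref{transp} in independent variables solves a transport equation in $\R^6$. In the variables $(x,y)$ it reads
\begin{equation}\label{As}
\partial_tA^s+\diver_x(A^s\bar u)+\diver_y(A^s\delta u)=A^s\bigl((\diver u)(x_1)+(\diver u)(x_2)\bigr).
\end{equation}
For bounded $y$, the field $\delta u$ is bounded in $L^2(Q_T)$. Since $\cC_k=A^0$, the convergence follows from the Arzel\`a--Ascoli theorem, and $\cC(0)=\cC^0$.

\paragraph{The limit equation.}
Test \eqref{As}, for $s=0$, with $\psi\in C_c^\infty(Q_T\times\R^3)$. The terms containing $\partial_t\psi$ and $\nabla_x\psi$ converge by (F1).

After a change of variables, each term on the right has the form $\int ab\diver u$, where
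\[
b(t,x)=\int a(t,x+\eta y)\Psi(t,x,y)\dd y
\]
and $\Psi$ is a test function with uniformly bounded derivatives. We have $|\nabla b|\le C/\eta$, and \eqref{transp} gives $\|\partial_tb\|_{L^2L^3}\le C/\eta$. Subtracting the equations for $a$ and $\vr$, we obtain
\[
\Bigl|\int ab\diver u\Bigr|=\Bigl|\int(\vr-a)D_tb\Bigr|\le C\eps/\eta\longrightarrow0 .
\]

In the term containing $\delta u$, replacing $u$ by $\phi_h*u$ costs at most $Ch/\eta$. We write the difference quotient as an integral along a segment and shift $x$. The term becomes
\[
\sum_{i,j}\int_0^1\!\!\int_{Q_T}\Theta^s_{ij}\,\partial_j(\phi_h*u_i)\dd x\dd t\dd s,\qquad
\Theta^s_{ij}=\int A^s\Psi\dd y,
\]
where now $\Psi=y_j(\partial_{y_i}\psi)(t,x-s\eta y,y)$. By \eqref{As}, $\Theta^s_{ij}$ satisfies the hypotheses of Lemma~\ref{flux}, with
\begin{align*}
S&=\int A^s\bigl[\partial_t\Psi+\bar u\cdot\nabla_x\Psi+\delta u\cdot\nabla_y\Psi+\bigl((\diver u)(x_1)+(\diver u)(x_2)\bigr)\Psi\bigr]\dd y,\\
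J&=\int A^s\Psi\,(u(x)-\bar u)\dd y .
\end{align*}
Its weak limit is $\int\cC\,y_j\partial_{y_i}\psi\dd y$ for every $s$. By the lemma and dominated convergence in $s$,
\begin{equation}\label{Ceq}
\partial_t\cC+\diver_x(\cC U)+\diver_y\bigl(\cC\,(y\cdot\nabla)U\bigr)=0 .
\end{equation}

\paragraph{Persistence.}
We solve \eqref{Ceq} along trajectories, as in \cite{LBL}. Test it in $y$ with a countable dense family of functions, extend by (F2), and apply \eqref{flow}. For almost every $x$, the function $c(t,y)=\cC(t,X(t,x),y)$ is then a bounded solution of
\[
\partial_tc+\diver_y(c\,B(t)y)=0,\qquad c(0)=\cC^0(x,\cdot),
\]
where $B(t)y=(y\cdot\nabla)U(t,X(t,x))$. The matrix $B$ is trace-free and integrable in time for almost every $x$. If $\dot{\mathsf F}=B\mathsf F$ and $\mathsf F(0)=\mathbb I$, it follows that $c(t,\mathsf F(t)y)=\cC^0(x,y)$. Being layered is invariant under invertible linear changes of variables, and the flow carries $\cM^0$ to $\cM(t)$. This proves the proposition.
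\end{proof}

\section{Absence of standing waves}\label{s5}

\subsection{Heuristic explanation}

On the time scale $\eps$ we expect the wave system
\begin{equation}\label{wave}
R\,\partial_\tau v+\nabla p=0,\qquad\beta\,\partial_\tau p+\diver v=0,
\end{equation}
where $\beta$ is the mean compressibility. For a time-periodic wave of mean zero, the time average of $\diver(Rv\otimes v)$ equals, up to a gradient,
\[
\tfrac12\overline{|v|^2}\,\nabla R+\tfrac12\overline{p^2}\,\nabla\beta .
\]
This is the force that could spoil \eqref{macro}. Across an interface the tangential part of $\nabla p$ is continuous, so the tangential part of $v$ jumps unless it vanishes. Viscosity forbids a jump. A surviving wave must therefore move normally to every interface, and it must also vanish at the wall. We now show that these constraints leave no wave.

\subsection{Rigorous argument}

\begin{proposition}\label{rigid}
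Let $R$ and $\beta$ be measurable and bounded between positive constants, with $R\in\cA$ a.e.\ outside a measurable set $\cM\subset\Omega$. Let $\omega\in\R\setminus\{0\}$, $w\in H_0^1(\Omega;\R^3)$ and $P\in H^1(\Omega)$ satisfy
\begin{equation}\label{mode}
\nabla P=Rw,\qquad\diver w=-\omega^2\beta P\quad\text{in }\Omega,\qquad w=0\quad\text{a.e. on }\cM .
\end{equation}
Suppose that $|\cM|>0$, or that $\Omega$ has a sharp edge, or that $\beta$ is constant and $\partial\Omega$ is as in Theorem~\ref{main}\,\textup{(iii)}. Then $w=0$ and $P=0$.
\end{proposition}

We use the strong unique continuation theorem for Dirac operators \cite{Ki,DO}. It states that if $W\in H^1_{\rm loc}$ satisfies $|\mathcal DW|\le C|W|$ on a connected open set, and $\|W\|_{L^2(B_\ell(x_0))}=O(\ell^n)$ for every $n$ at some point $x_0$, then $W=0$. It applies to the operator $\mathcal D(P,w)=(-\diver w,\nabla P+\curl w)$, whose square is $-\Delta$.

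\begin{lemma}\label{ucp}
If $W=(P,w)\in H^1_{\rm loc}$ satisfies $|\nabla P|+|\diver w|+|\curl w|\le C|W|$ on a connected open set and vanishes on a set $Z$ of positive measure, then $W=0$.
\end{lemma}

\begin{proof}
We follow \cite{FG}. The div--curl identity, applied to $W$ times a cutoff, gives $\|W\|_{L^6(B_\ell)}\le C\ell^{-1}\|W\|_{L^2(B_{2\ell})}$. For balls centred at a density point of $Z$,
\[
\|W\|_{L^2(B_\ell)}\le|B_\ell\setminus Z|^{1/3}\|W\|_{L^6(B_\ell)}=o(1)\,\|W\|_{L^2(B_{2\ell})} .
\]
By iteration, $W$ vanishes to infinite order at that point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
\emph{The wave is irrotational.}
Since $w=0$ on $\cM$, we may redefine $R$ there and assume that $R\in\cA$ a.e. For a constant vector $e$, the field $b=w\times e$ is in $H^1$, and $\diver(Rb)=0$ because $Rw$ is a gradient. The renormalization theorem of \cite{DL} gives
\[
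\diver\bigl(Rf(R)b\bigr)=-R^2f'(R)\diver b\qquad\text{for all }f\in C^1(\R).
\]
As $\cA$ is compact with empty interior, we can cut it into finitely many pieces of small diameter separated by gaps. So there are $f_n\in C^1$ with $f_n'=0$ on $\cA$ and $\xi f_n(\xi)\to1$ uniformly for $\xi\in\cA$. Letting $n\to\infty$ gives $\diver b=0$. Hence $\curl w=0$.

\paragraph{A mixed set of positive measure.}
Almost everywhere on $\cM$ we have $\nabla w=0$, and so $P=0$ by \eqref{mode}. Lemma~\ref{ucp} concludes the proof in this case.

\paragraph{Reduction to a free boundary problem.}
In the other two cases, extend $w$ by zero. By (F2), $Rw$ is curl-free in $\R^3$. Thus $P$ extends to $\R^3$ with $\nabla P=Rw$, and it is locally constant outside $\overline\Omega$. With $\Gamma(x)=-1/(4\pi|x|)$, we have
\[
w=\nabla\Phi,\qquad\Phi=\Gamma*(F\mathbf 1_\Omega),\qquad F=-\omega^2\beta P .
\]
Since $P\in L^6(\Omega)$, we get $w\in W^{1,6}\subset L^\infty$. Hence $P$ is Lipschitz and $F$ is bounded.

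Place the distinguished boundary point at the origin. If $P(0)=0$, then $(P,w)$ vanishes on an open exterior set, and Lemma~\ref{ucp} applies in $\R^3$. Otherwise we may change sign so that $F\ge c>0$ in $\Omega$ near the origin. We show that this is impossible.

\paragraph{A sharp edge.}
As $F$ is bounded, $\nabla w\in{\rm BMO}(\R^3)$. This function vanishes on $B_\ell\setminus\overline\Omega$, which fills a fixed proportion of $B_\ell$ because $\Omega$ is Lipschitz. The averages of $\nabla w$ over $B_\ell$ therefore stay bounded as $\ell\to0$.

On the other hand, the Newtonian potential of a ball is $C^{1,1}$, radial and quadratic inside, and a multiple of $\Gamma$ outside. Consequently
\[
\frac1{|B_\ell|}\int_{B_\ell}\partial_1w_2=-\frac3{4\pi}\int_{\Omega\setminus B_\ell}\frac{x_1x_2}{|x|^5}F\dd x .
\]
The kernel is homogeneous of degree $-3$. A dyadic shell of small radius thus contributes to the last integral at least
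\[
c\int_{\mathcal K\cap(B_1\setminus B_{1/2})}\frac{x_1x_2}{|x|^5}\dd x-o(1).
\]
The first term is positive, since the Lipschitz condition gives $\mathcal K$ positive measure in this shell. The averages diverge, a contradiction.

\paragraph{A smooth boundary.}
Now $\beta$ is constant, so $F$ is Lipschitz and $\nabla F$ is parallel to $\nabla\Phi$. Normalize $F(0)=1$, and subtract a constant so that $\Phi=|\nabla\Phi|=0$ on $\partial\Omega$ near the origin. Lemma~\ref{analytic} below shows that $\partial\Omega$ is analytic there, again a contradiction.
\end{proof}

The classical analyticity theorem of \cite{KN} requires analytic data. Here $F$ is only Lipschitz, but it is constant on the level sets of $\Phi$. We use $\Phi$ as a coordinate and apply Angenent's parameter trick \cite{An} along its level sets.

\begin{lemma}\label{analytic}
Let $\partial\Omega$ be of class $C^{2+\nu}$ near $0\in\partial\Omega$. Suppose that near $0$ a function $\Phi\in W^{2,6}$ satisfies $\Delta\Phi=F$ in $\Omega$ and $\Phi=|\nabla\Phi|=0$ on $\partial\Omega$. Assume that $F$ is Lipschitz, $F(0)=1$ and $\nabla F\times\nabla\Phi=0$ a.e. Then $\partial\Omega$ is real analytic near $0$.
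\end{lemma}

\begin{proof}
\emph{Change of variables.}
Let $e_3$ be the inner normal at $0$. By Schauder's theory, $\Phi$ is $C^{2+\nu}$ up to the boundary near $0$, and the boundary conditions give $\nabla^2\Phi(0)=e_3\otimes e_3$. Let $d$ be the normal coordinate in a $C^{2+\nu}$ chart flattening the boundary. By Taylor's formula, $\Phi/d^2$ and $\nabla\Phi/d$ belong to $C^\nu$. So $\xi=\sqrt{2\Phi}$ is $C^{1+\nu}$ up to the boundary, with $\nabla\xi(0)=e_3$.

We use $(x',\xi)$ as coordinates and write $x_3=\xi+g(x',\xi)$. Then $g$ is $C^{1+\nu}$ for $\xi\ge0$ and $C^2$ for $\xi>0$, and $\nabla g(0)=0$. The boundary is the graph of $g(\cdot,0)$, and $F$ is a Lipschitz function of $\xi$ alone. With $\mathsf h=\xi+g$, the equation $\diver_x(\xi\nabla_x\xi)=F$ becomes
\[
\mathsf h_\xi F=-\xi\Delta'\mathsf h+\partial_\xi\Bigl(\xi\,\frac{1+|\nabla'\mathsf h|^2}{\mathsf h_\xi}\Bigr).
\]
Multiplying by $\xi/\mathsf h_\xi$, we obtain
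\begin{equation}\label{hodo}
\diver\bigl(\xi^2[\mathcal L(\nabla g)+\mathsf f(\xi)e_3]\bigr)=0,
\end{equation}
where derivatives are now taken in $(x',\xi)$, and
\[
\mathcal L(q)=\Bigl(\frac{q'}{1+q_3},\ \frac12-\frac{1+|q'|^2}{2(1+q_3)^2}\Bigr),\qquad\mathsf f(\xi)=\int_0^1s\,(F(s\xi)-1)\dd s .
\]
The map $\mathcal L$ is analytic near $0$, with $\mathcal L(0)=0$ and $D\mathcal L(0)=\mathbb I$, and $\mathsf f$ is Lipschitz. After a dilation we may assume that \eqref{hodo} holds in the half-ball $B_3^+$ and that $\|\nabla g\|_{C^\nu}$ is as small as we wish there.

\paragraph{The linear problem.}
Put $\nu'=\nu/2$, and let $G\in C^{\nu'}(\overline{\R^3_+};\R^3)$ be supported in $B_2$. We solve
\[
\diver(\xi^2\nabla\mathsf k)=\diver(\xi^2G)\ \text{ in }\{\xi>0\},\qquad\mathsf k\to0\ \text{ at infinity}.
\]
Let $\mathsf k_1$ be $\xi$ times the mollification of $G_3(\cdot,0)$ at scale $\xi$, multiplied by a fixed cutoff equal to one on $B_2$. Then $\|\mathsf k_1\|_{C^{1+\nu'}}\le C\|G\|_{C^{\nu'}}$, and the third component of $\widetilde G=G-\nabla\mathsf k_1$ vanishes at $\xi=0$.

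Write $\xi=|Z|$ with $Z\in\R^3$. The field $(\widetilde G',\widetilde G_3Z/|Z|)$ is of class $C^{\nu'}$ and compactly supported in $\R^5$, and its divergence is $\xi^{-2}\diver(\xi^2\widetilde G)$. On functions radial in $Z$, the Laplacian of $\R^5$ is $\xi^{-2}\diver(\xi^2\nabla\,\cdot\,)$. The Newtonian potential in $\R^5$ therefore gives the remaining part $\mathsf k-\mathsf k_1$, with a $C^{1+\nu'}$ bound.

Thus $\mathcal TG=\nabla\mathsf k|_{B_2^+}$ is a bounded linear operator in $C^{\nu'}$. Bounded decaying solutions are unique, because $\{Z=0\}$ is a removable set for bounded harmonic functions in $\R^5$.

\paragraph{Tangential translations.}
Take $\zeta\in C_c^\infty(B_1)$ equal to one near $0$, and $\zeta_1\in C_c^\infty(B_2)$ equal to one on $B_1$. For small $\lambda\in\R^2$ set
\[
\Psi_\lambda(x',\xi)=(x'+\lambda\zeta(x',\xi),\xi),\qquad M_\lambda=(D\Psi_\lambda)^{-1}.
\]
This change of variables preserves $\xi$. So $g_\lambda=g\circ\Psi_\lambda$ solves $\diver(\xi^2\mathcal B_\lambda(\nabla g_\lambda))=0$, where
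\[
\mathcal B_\lambda(q)=(\det D\Psi_\lambda)\,M_\lambda\bigl[\mathcal L(M_\lambda^{\mathsf T}q)+\mathsf fe_3\bigr].
\]
Both $g_\lambda-g$ and $\mathcal B_\lambda(\nabla g_\lambda)-\mathcal B_0(\nabla g)$ vanish outside $B_1$. By the uniqueness just proved, $V=\nabla(g_\lambda-g)$ satisfies
\[
V=\mathcal T\Bigl[\zeta_1\bigl(V-\mathcal B_\lambda(\nabla g+V)+\mathcal B_0(\nabla g)\bigr)\Bigr].
\]
The right-hand side is analytic in $(\lambda,V)$ near the origin of $\R^2\times C^{\nu'}(\overline{B_2^+})$, and it vanishes there. Its derivative in $V$ at the origin is $\mathcal T\zeta_1(\mathbb I-D\mathcal L(\nabla g))$, which has norm less than one. By the analytic implicit function theorem, the equation has a unique small solution, and this solution is analytic in $\lambda$. It coincides with $\nabla(g_\lambda-g)$, which tends to zero in $C^{\nu'}$ as $\lambda\to0$ because $\nu'<\nu$. Evaluating at the origin, we find that $\lambda\mapsto\nabla'g(\lambda,0)$ is analytic.
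\end{proof}

\section{Identification of the fast oscillations}\label{s6}

From now on we keep the subsequence chosen in Sections~\ref{s3} and \ref{s4}. For $N\ge1$, let $G_k^N$ be the set of times $t\in(0,T)$ such that
\begin{equation}\label{good}
\|u_k(t)\|_{H^1}^2\le N\qquad\text{and}\qquad\sup_{\ell>0}\frac1{2\ell}\int_{(t-\ell,t+\ell)\cap(0,T)}\|u_k(s)\|_{H^1}^2\dd s\le N .
\end{equation}
The Hardy--Littlewood maximal inequality gives $|(0,T)\setminus G_k^N|\le C/N$.

\begin{proposition}\label{slice}
For every $N$ and almost every $t\in(0,T)$,
\[
\mathbf 1_{G_k^N}(t)\,\|u_k(t)-U(t)\|_{L^2}\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Fix $t$ outside the null sets of the previous sections, and such that $m_k(t)=\vr_k(t)u_k(t)$ for all $k$. Take any subsequence along which $t\in G_k^N$. It suffices to find a further subsequence along which $u_k(t)\to U(t)$ in $L^2$. In this proof $R$ stands for $R(t)$.

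\paragraph{The fast limit.}
Write $\hat F(\tau,x)=F(t+\eps\tau,x)$. The equations become
\begin{align}
\partial_\tau\hat\sigma+\diver(\hat z\hat u)&=0,\label{f1}\\
\partial_\tau\hat m+\nabla\hat p&=\eps\diver\bigl(\St(D\hat u)-\hat m\otimes\hat u\bigr),\label{f2}\\
\partial_\tau f(\hat a)&=\eps\bigl(f(\hat a)\diver\hat u-\diver(f(\hat a)\hat u)\bigr).\label{f3}
\end{align}
By \eqref{good} and \eqref{est2}, along a subsequence $\hat u_k\rightharpoonup v$ in $L^2_{\rm loc}(\R;H_0^1)$, where
\begin{equation}\label{vb}
v\in L^\infty(\R;L^2),\qquad\frac1{2\Lambda}\int_{-\Lambda}^\Lambda\|v\|_{H^1}^2\dd\tau\le N\quad\text{for all }\Lambda>0 .
\end{equation}
By \eqref{f3}, we may assume that $\hat a_k\to R$ and $\hat\beta_k:=1/\gamma(\hat a_k)\to\beta$ weakly in $L^2(\Omega)$, locally uniformly in $\tau$. The limit $\beta$ is independent of $\tau$ and is bounded between positive constants. It is constant if $\gamma$ is.

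By \eqref{est4}, we may also assume that $\hat\sigma_k$ and $\gamma(\hat a_k)\hat\sigma_k$ converge weakly-* in $L^\infty_{\rm loc}(\R;L^{3/2})$ to some $\sigma,p\in L^\infty(\R;L^{3/2})$. The functions $\hat p_k$ differ from $\gamma(\hat a_k)\hat\sigma_k$ by $O(\eps)$ in $L^\infty L^1$. Finally, \eqref{est3}, \eqref{f2} and (F1) give
\begin{equation}\label{mfast}
\hat m_k\to Rv\quad\text{weakly in }L^{6/5}(\Omega),\text{ locally uniformly in }\tau .
\end{equation}
In the limit, $\partial_\tau\sigma+\diver v=0$ and $R\,\partial_\tau v+\nabla p=0$.

\paragraph{The mean compressibility.}
We claim that $\sigma=\beta p$, so that $(v,p)$ solves \eqref{wave}. Let $B$ be a small ball in $\Omega$ and $\psi\in C_c^\infty(\R\times B)$. Take $\psi_1\in C_c^\infty(B)$ equal to one on the spatial support of $\psi$, and set
\[
\Xi_k=\nabla\Gamma*(\psi_1\hat\beta_k),\qquad\Xi=\nabla\Gamma*(\psi_1\beta).
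\]
Then $\Xi_k\to\Xi$ locally uniformly, and $\nabla\Xi_k$ is bounded in $L^\infty L^q$ for every $1<q<\infty$. By \eqref{f3}, $\partial_\tau\Xi_k=O(\eps)$ in $L^2_{\rm loc}L^6$. Moreover $\diver(\psi\Xi_k)=\psi\hat\beta_k+\nabla\psi\cdot\Xi_k$ is bounded. In view of \eqref{est3}, $\psi\Xi_k$ is an admissible test function in \eqref{f2}, and the right-hand side contributes $O(\eps)$. Since $\hat\beta_k\hat p_k-\hat\sigma_k\to0$ in $L^\infty L^1$, we get
\[
\iint\bigl[Rv\cdot\Xi\,\partial_\tau\psi+p\,\nabla\psi\cdot\Xi+\psi\sigma\bigr]=0 .
\]
Testing the limit momentum equation with $\psi\Xi$ gives the same identity with $\beta p$ in place of $\sigma$. This proves the claim.

\paragraph{The mixed set does not vibrate.}
In case (i) we show that
\begin{equation}\label{frozen}
v\text{ is independent of }\tau\text{ on }\cM(t).
\end{equation}
Take $\vartheta\in C_c^\infty(\R)$, $\psi\in C_c^\infty(\Omega\times\R^3)$ and $e\in\R^3$, and define
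\[
b_k(x)=\int a_k(t,x-\eta y)\,\psi(x-\eta y,y)\dd y,\qquad\varphi_k=\eta\curl(b_ke).
\]
The field $\varphi_k$ is divergence-free, and
\[
\varphi_k(x)=\int a_k(t,x-\eta y)\,(\nabla_y\psi)(x-\eta y,y)\times e\dd y,\qquad|\varphi_k|+\eta|\nabla\varphi_k|\le C .
\]
Testing \eqref{f2} with $\vartheta\varphi_k$ gives $\iint\vartheta'\hat m_k\cdot\varphi_k=O(\eps/\eta)$.

By \eqref{est3} we may replace $\hat m_k$ here by $\hat a_k\hat u_k$. We may then replace $\hat a_k(\tau)$ by $a_k(t)$. Indeed, \eqref{f3} and \eqref{good} bound their difference by $C\eps$ in the dual of $H^1$, while $\|\hat u_k\cdot\varphi_k\|_{H^1}\le C\eta^{-1}\|\hat u_k\|_{H^1}$.

The functions $\int\vartheta'\hat u_k\dd\tau$ are bounded in $H^1$, so they converge strongly in $L^2$ to $v_\vartheta=\int\vartheta'v\dd\tau$. Hence $\int a_k(t)\,v_\vartheta\cdot\varphi_k\to0$. Shifting $x$ by $\eta y$ and passing to the limit, we find
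\[
\iint\cC(t,x,y)\,v_\vartheta(x)\cdot\bigl(\nabla_y\psi(x,y)\times e\bigr)\dd x\dd y=0 .
\]
Therefore $v_\vartheta(x)\times\nabla_y\cC(t,x,\cdot)=0$ in distributions, for almost every $x$. Wherever $v_\vartheta(x)\neq0$, the function $\cC(t,x,\cdot)$ is thus layered. By Proposition~\ref{corr}, $v_\vartheta=0$ a.e.\ on $\cM(t)$, which is \eqref{frozen}. In cases (ii) and (iii), $\cM(t)$ is null and \eqref{frozen} is trivial.

\paragraph{The fast limit is stationary.}
Fix $\omega\ne0$. By \eqref{vb}, along some sequence $\Lambda\to\infty$ the means
\[
\frac1{2\Lambda}\int_{-\Lambda}^\Lambda e^{-i\omega\tau}(v,p)\dd\tau
\]
converge weakly in $H_0^1\times L^{3/2}$ to a pair $(v_\omega,p_\omega)$. As $v$ and $p$ are bounded in time, \eqref{wave} gives
\[
i\omega Rv_\omega+\nabla p_\omega=0,\qquad i\omega\beta p_\omega+\diver v_\omega=0 .
\]
In particular $p_\omega\in H^1$, and $v_\omega=0$ on $\cM(t)$ by \eqref{frozen}. The real and imaginary parts of $(w,P)=(-i\omega v_\omega,p_\omega)$ satisfy \eqref{mode}. By \eqref{pure} and Proposition~\ref{rigid}, $p_\omega=0$.

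Let $(Y_j)_{j\ge0}\subset H^1(\Omega)$ be an orthonormal basis of $L^2(\beta\dd x)$ consisting of eigenfunctions,
\[
\int R^{-1}\nabla Y_j\cdot\nabla\psi=\omega_j^2\int\beta Y_j\psi\qquad\text{for all }\psi\in H^1(\Omega).
\]
Here $Y_0$ is constant and $\omega_j>0$ for $j\ge1$. Put $c_j(\tau)=\int\beta pY_j$. After mollification in $\tau$, the function $p$ takes values in $H^1$. So \eqref{wave} yields
\[
c_j'=\int v\cdot\nabla Y_j,\qquad c_j''=-\omega_j^2c_j .
\]
For $j\ge1$, $c_j$ is a combination of $e^{\pm i\omega_j\tau}$ with coefficients $\int\beta p_{\pm\omega_j}Y_j=0$. Also $c_0'=0$. Hence $p$ is a constant. By \eqref{wave}, $v$ is independent of $\tau$ and $\diver v=0$.

\paragraph{Identification of the limit.}
By \eqref{good}, we may assume that $u_k(t)$ converges strongly in $L^2$ to some $\tilde v$. Then $m_k(t)\rightharpoonup R\tilde v$, and \eqref{mfast} at $\tau=0$ gives $\tilde v=v$. By \eqref{sol},
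\[
\int_\Omega R\,(v-U(t))\cdot\psi=0
\]
for all divergence-free $\psi\in C_c^\infty(\Omega)$. Since $\Omega$ is Lipschitz, these fields are dense in the divergence-free subspace of $H_0^1$. Taking $\psi=v-U(t)$, we conclude that $v=U(t)$.
\end{proof}

\section{Passage to the limit in the momentum equation and the energy inequality}\label{s7}

By \eqref{est2}, $U\in L^\infty L^2$. Proposition~\ref{slice} and dominated convergence give
\[
\int_{G_k^N}\|u_k-U\|_{L^2}^2\dd t\longrightarrow0 .
\]
On the remaining times, \eqref{est2} yields
\[
\int_{(0,T)\setminus G_k^N}\|u_k-U\|_{L^2}^2\dd t\le\frac CN+C\eps_k^{4/3}.
\]
Letting $k\to\infty$ and then $N\to\infty$, we obtain $u_k\to U$ in $L^2(Q_T)$.

By \eqref{est1} and the bound on $u_k$ in $L^2L^6$, the tensor $(\vr_k-a_k)u_k\otimes u_k$ tends to zero in $L^1(Q_T)$. Since $a_k\weakstar R$, it follows that
\[
\vr_ku_k\otimes u_k\rightharpoonup RU\otimes U\quad\text{in }L^1(Q_T).
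\]
We may now pass to the limit in the momentum equation with a divergence-free test function. This gives \eqref{weakmacro}.

Finally, $\int_\Omega\St(Du_k):Du_k\ge\mu\int_\Omega|\nabla u_k|^2$ and $H\ge0$. Multiply the energy inequality by a nonnegative test function of time and integrate. The convergence of $\vr_k|u_k|^2$ and the weak lower semicontinuity of the dissipation give \eqref{enmacro} for almost every $t$. Theorem~\ref{main} is proved.\hfill$\square$

\end{document}
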